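\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,palatino}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathbf{\Gamma}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Every Laplacian Can Be Rounded:\\ Spectral Clustering Without a Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spectral clustering replaces the span of the bottom $k$ eigenvectors of a graph Laplacian $L$ by the span of the indicator vectors of a partition. Known guarantees for this step require the graph to be well clustered. We give one that holds in every graph. The bottom eigenspace approximates each vector $f$ with squared error at most $\langle f,Lf\rangle/\lambda_{k+1}$, and no $k$-dimensional subspace has a better bound. We prove that a partition into at most $(1+\eps)k$ parts achieves the same bound up to a factor $O_\eps(\log k)$. A single hierarchy of partitions does this for all $k$ at once, and it can be found in polynomial time. Both losses are necessary: the factor can be $\Omega(k)$ with exactly $k$ parts, and $\Omega(\log k)$ even with $k^2$ parts.

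We give two applications. First, suppose that $\lambda_{r+1}$ exceeds the optimum by a factor $\mathrm{polylog}(r)$. Then in polynomial time we approximate sparsest cut within $\widetilde O(\sqrt{\log r})$, and $k$-way expansion with exactly $k$ sets within $O(\log^3 r)$. For sparsest cut, the known ratio in terms of $r$ was $O(\sqrt r)$, under a constant factor gap. Second, every reversible Markov chain has a nearly optimal coarse-graining into sets of states, and every Laplacian has a nearly optimal multigrid coarse space made of aggregates.
\end{abstract}

\section{Introduction}

This paper is about the following question. If nothing is assumed about a graph, how well can the bottom eigenspace of its Laplacian be replaced by a partition of the nodes?

A spectral method first computes $k$ eigenvectors and then rounds them to clusters. Sinop~\cite{Sin16} posed the second step as a problem about subspaces: find a space of piecewise constant vectors that makes a small angle with the eigenspace. He showed how to find one whenever a very good one exists, as it does when the graph consists of $k$ well separated clusters. Most graphs are not of this form. Partitions are nevertheless used in place of eigenspaces on all kinds of graphs, in clustering, in multigrid solvers and in the coarse-graining of Markov chains.

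To say what such a replacement should achieve, recall what makes the eigenspace special. Let $0=\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of the Laplacian $L$, and call $\En(f)=\langle f,Lf\rangle$ the energy of $f$. The max--min form of the Courant--Fischer principle is
\begin{equation}\label{eq:cf}
\lambda_{k+1}=\max_{\dim W=k}\ \min_{f\notin W}\ \frac{\En(f)}{\mathrm{dist}(f,W)^2},
\end{equation}
and the bottom eigenspace attains the maximum. It is the best $k$-dimensional space for approximating all vectors of low energy. Formally, we study \eqref{eq:cf} when $W$ must consist of the vectors that are constant on the parts of a partition $\Gamma$. The inner minimum is then the \emph{gap} of $\Gamma$,
\[
\gamma(\Gamma)=\min_f\ \frac{\En(f)}{\sum_{P\in\Gamma}\sum_{u\in P}\mu_u\,(f_u-\overline f_P)^2},
\]
where $\mu$ denotes the node weights and $\overline f_P$ is the mean of $f$ on $P$. By \eqref{eq:cf}, a partition into $k$ parts has $\gamma(\Gamma)\le\lambda_{k+1}$.

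Our main contribution is a converse. In every graph, we find a partition with
\[
|\Gamma|\le(1+\eps)k\qquad\text{and}\qquad \gamma(\Gamma)\ \ge\ \Omega_\eps\Big(\frac{\lambda_{k+1}}{\log k}\Big).
\]
The partitions for different values of $k$ can be taken to be nested. Thus one hierarchical clustering does the work of the whole spectral decomposition, up to a logarithm. The logarithm is optimal, and the extra parts cannot be avoided.

We also apply this result to cut problems. A graph with $r$ small eigenvalues turns out to be equivalent, as far as its sparse cuts are concerned, to an instance with $2r$ terminals. Approximation ratios that depend on $\log n$ therefore become ratios that depend on $\log r$.

\subsection{Related Work}

Guarantees for spectral clustering usually compare $\lambda_{k+1}$ with the $k$-way expansion $\phi_k$. When $\phi_k$ is much smaller than $\lambda_{k+1}$, the eigenspace is close to the span of the optimal clusters~\cite{PSZ17,Sin16}. The algorithm of~\cite{Sin16} then recovers each cluster up to a relative error $O(\sqrt{\phi_k/\lambda_{k+1}})$. Koutis and Miller~\cite{KM08} showed that low eigenvectors are nearly piecewise constant, given a decomposition into well connected clusters.

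The higher-order Cheeger inequalities~\cite{LOT14,LRTV12} need no assumption. Their sharp form, $\phi_k\le O(\sqrt{\lambda_k\log k})$, was proved recently by Li~\cite{Li26}. These inequalities discretize the \emph{min--max} form of the Courant--Fischer principle: they produce $k$ sets with small boundary. They do not assert that these sets approximate the other vectors of low energy. Our theorem discretizes the \emph{max--min} form, and it loses no square root.

Two earlier results are closest to ours. Kwok, Lau, Lee, Oveis Gharan and Trevisan~\cite{KLLOT13} showed that any one vector $f$ is within squared distance $O(\En(f)/\lambda_k)$ of a step function with $O(k)$ steps. There the partition depends on $f$, whereas we need one partition for all $f$. Oveis Gharan and Trevisan~\cite{OT14} partition a graph into at most $k$ parts, each inducing a subgraph of conductance $\Omega(\lambda_{k+1}/k^2)$; see also~\cite{SZZ26}. Through Cheeger's inequality, this controls the variance inside the parts with a loss that is polynomial in $k$ and $1/\lambda_{k+1}$. Our parts need not induce expanders, since we let the edges outside a part help to hold it together.

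The quantity $\gamma(\Gamma)$ is well known in numerical analysis, where it governs the convergence of aggregation multigrid~\cite{XZ17}. Similar projection errors govern Markov state models~\cite{SNS10} and graph coarsening~\cite{Lou19}. We know of no earlier bound on the best achievable $\gamma(\Gamma)$ that holds for all graphs and is within a polylogarithmic factor of $\lambda_{k+1}$.

On the algorithmic side, suppose that $\lambda_{r+1}$ is a large enough constant times the optimum. Guruswami and Sinop~\cite{GS13} approximate sparsest cut within a constant in time $2^{O(r)}\mathrm{poly}(n)$. In polynomial time the known ratio in terms of $r$ is $O(\sqrt r)$~\cite{DHV16,RV17}, to be compared with $O(\sqrt{\log n})$ for general graphs~\cite{ARV09}. For $k$-way expansion, Louis and Makarychev~\cite{LM14} obtain the ratio $O(\sqrt{\log n\log k})$ with $(1-\eps)k$ sets.

\subsection{Organization}

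Section~\ref{sec:notation} fixes notation and Section~\ref{sec:results} states our results. We describe the algorithm in Section~\ref{sec:algo} and analyze it in Section~\ref{sec:analysis}. Section~\ref{sec:apps} contains the applications:
\begin{itemize}
\item (Section~\ref{sec:app-cuts}) sparsest cut and $k$-way expansion when few eigenvalues are small;
\item (Section~\ref{sec:app-matrix}) approximating eigenspaces, random walks and linear systems by partitions.
\end{itemize}
Section~\ref{sec:lower} shows that the main theorem is tight. Two standard matrix estimates are proved in Section~\ref{sec:omitted}.

\section{Notation and Background}\label{sec:notation}

A graph $G$ has a set $V$ of $n$ nodes, node weights $\mu_u>0$ and symmetric edge weights $C_{uv}\ge0$. For a map $f$ from $V$ to a Euclidean space, let
\[
\|f\|^2=\sum_u\mu_u|f_u|^2,\qquad \En(f)=\sum_{\{u,v\}}C_{uv}|f_u-f_v|^2 .
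\]
The Laplacian $L$ is the operator that is self-adjoint for the $\mu$-weighted inner product and satisfies $\langle f,Lf\rangle=\En(f)$. Unit node weights give the combinatorial Laplacian, and degrees give the normalized one. We write $\varphi_1,\dots,\varphi_n$ for orthonormal eigenvectors with eigenvalues $\lambda_1\le\dots\le\lambda_n$. Logarithms written $\log$ are to base $2$. Running times count operations on real numbers, with eigendecompositions treated as exact.

\paragraph{Matrices.} For symmetric matrices we write $X\bullet Y=\tr(XY)$. For $X\succeq0$ we write $|z|_X^2=z^TXz$. We use the following result of Reis and Rothvoss. Their algorithm is randomized, and a deterministic one appears in~\cite{LWZ25}.

\begin{theorem}[Partial coloring \cite{RR20,LWZ25}]\label{thm:pc}
There are absolute constants $c_0,C_0>0$ with the following property. Let $A_1,\dots,A_m$ be positive semidefinite $d\times d$ matrices with $\sum_iA_i\preceq I$ and $m\ge C_0d$. In polynomial time one can find $\xi\in[-1,1]^m$ with at least $c_0m$ entries equal to $\pm1$ and $\|\sum_i\xi_iA_i\|_2\le C_0\sqrt{d/m}$.
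\end{theorem}

\paragraph{Partitions.} For a partition $\Gamma$ of $V$, let $\G^\Pi$ be the orthogonal projection onto the vectors that are constant on each part. Let $\G^\perp=I-\G^\Pi$.

\begin{definition}
The gap $\gamma(\Gamma)$ is the largest $g$ with $g\|\G^\perp f\|^2\le\En(f)$ for all $f\in\R^V$. The partition into singletons has infinite gap.
\end{definition}

The same inequality then holds for vector-valued $f$, one coordinate at a time. Refining a partition cannot decrease its gap.

\paragraph{Spectral embeddings.} Suppose that $G$ is connected and $1\le k<n$, and scale the edge weights so that $\lambda_{k+1}=1$. We use two embeddings of the nodes in $\R^k$:
\[
x_u=\big(\varphi_1(u),\dots,\varphi_k(u)\big),\qquad
y_u=\Big(0,\frac{\varphi_2(u)}{\sqrt{\lambda_2}},\dots,\frac{\varphi_k(u)}{\sqrt{\lambda_k}}\Big).
\]
The \emph{leverage} of a set $S$ is $\ell(S)=\sum_{u\in S}\mu_u|x_u|^2$. Let $Q$ be the projection onto the span of $\varphi_1,\dots,\varphi_k$, applied coordinatewise to vector-valued maps. The following facts are immediate from the spectral theorem.

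\begin{proposition}\label{prop:basic}
With the normalization $\lambda_{k+1}=1$:
\begin{enumerate}
\item[(a)] $\sum_u\mu_ux_ux_u^T=I$, and so $\ell(V)=k$.
\item[(b)] $\En(X^{1/2}y)\le\tr X$ for every $X\succeq0$.
\item[(c)] $\|\Psi-Q\Psi\|^2\le\En(\Psi-Q\Psi)\le\En(\Psi)$ for every map $\Psi$.
\item[(d)] If $f\in\R^V$ and $Qf=f$, then $f_u=\mathrm{const}+\langle b,y_u\rangle$ for some $b$ with $|b|^2=\En(f)$.
\end{enumerate}
\end{proposition}

\subsection{Graph Partitioning}

Write $C(S,\overline S)$ for the weight of the edges leaving $S$. The expansion of a nonempty set $S$ is $C(S,\overline S)/\mu(S)$.

\begin{definition}[\textsc{$k$-expansion}]
The $k$-way expansion $\phi_k$ is the minimum, over $k$ disjoint nonempty sets, of the largest expansion among them.
\end{definition}

The case $k=2$ is the uniform sparsest cut problem.

\section{Our Contributions}\label{sec:results}

A \emph{dendrogram} is a sequence of partitions $\Gamma_1,\dots,\Gamma_n$ of $V$ in which $\Gamma_m$ has $m$ parts and $\Gamma_{m+1}$ refines $\Gamma_m$. Our main result is the following.

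\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, given any graph and any $\eps\in(0,1]$, one can compute in polynomial time a dendrogram with
\[
\gamma(\Gamma_m)\ \ge\ c\,\eps^4\,\frac{\lambda_{k+1}}{\log(2k)}
\qquad\text{whenever } 1\le k<n \text{ and } \lfloor(1+\eps)k\rfloor\le m\le n .
\]
\end{theorem}

\begin{remark}[Haar bases]
Each step of a dendrogram splits one part in two, and so defines one Haar wavelet. Together with the constant vector, these wavelets form an orthonormal basis. By Theorem~\ref{thm:main}, the first $2k$ basis vectors approximate every $f$ with squared error $O(\log 2k)\cdot\En(f)/\lambda_{k+1}$.
\end{remark}

The dependence on $k$ is optimal, and some dependence on $\eps$ is needed. We do not determine the best power of $\eps$.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(a)] For every $k\ge2$, there is a graph with $\lambda_{k+1}>0$ in which every partition into at most $k^2$ parts has $\gamma(\Gamma)\le100\,\lambda_{k+1}/\log k$.
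\item[(b)] For all positive integers $D$ and $t$, and $k=tD$, there is a graph with $\lambda_{k+1}>0$ in which every partition into fewer than $(1+1/D)k$ parts has $\gamma(\Gamma)\le2\lambda_{k+1}/(D+1)$.
\end{enumerate}
\end{theorem}

Taking $t=1$ in (b) shows that the loss is linear in $k$ if exactly $k$ parts are required.

Next we turn to \textsc{$k$-expansion}. In contrast with~\cite{Sin16}, the index $r$ below may be much larger than $k$, and the guarantee is on the expansion of the output.

\begin{theorem}\label{thm:cuts}
There is an absolute constant $K_1$ such that the following holds. Let $4\le r<n$, let $\delta\in(0,1]$, and suppose that $\lambda_{r+1}>0$ and
\[
\lambda_{r+1}\ \ge\ K_1\,\delta^{-1}\,\alpha\,\log r\cdot\phi_k .
\]
Then one can find $k$ disjoint nonempty sets, each of expansion at most $(1+\delta)\alpha\phi_k$, in each of the following cases:
\begin{enumerate}
\item[(a)] for $k=2$ and some $\alpha=O(\sqrt{\log r}\,\log\log r)$, in polynomial time;
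\item[(b)] for every $k$ and some $\alpha=O(\log^3r)$, in polynomial time;
\item[(c)] for every $k$ and $\alpha=1$, in time $2^{O(r)}\mathrm{poly}(n)$.
\end{enumerate}
\end{theorem}

The ratio in (a) is exponentially smaller than the $O(\sqrt r)$ of~\cite{DHV16,RV17}. In return, we ask for a gap that is larger by a factor $\mathrm{polylog}(r)$.

Finally, partitions can stand in for eigenspaces in three standard approximation tasks.

\begin{corollary}\label{cor:matrix}
Let $G$ be connected and $1\le k<n$. In polynomial time one can find a partition $\Gamma$ with at most $2k$ parts such that, for $g=c\lambda_{k+1}/\log(2k)$:
\begin{enumerate}
\item[(a)] Every $f$ in the span of the bottom $j$ eigenvectors has $\|\G^\perp f\|^2\le(\lambda_j/g)\|f\|^2$.
\item[(b)] The random walk $H_t=e^{-tL}$ satisfies $\|H_t-\G^\Pi H_t\G^\Pi\|_2\le1/\sqrt{tg}$ for all $t>0$.
\item[(c)] For $\Lambda\ge\lambda_n$, consider the two-grid method with aggregates $\Gamma$ and smoother $I-L/\Lambda$. Each cycle multiplies the energy of the error by at most $1-g/\Lambda$.
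\end{enumerate}
\end{corollary}

The operator $\G^\Pi H_t\G^\Pi$ in (b) is a Markov chain on the parts. It is accurate for $t\gg\log(2k)/\lambda_{k+1}$, while no operator of rank $k$ is accurate for $t\ll1/\lambda_{k+1}$. In (c), using the bottom eigenspace itself as the coarse space gives the factor $(1-\lambda_{k+1}/\Lambda)^2$.

\section{Our Algorithm}\label{sec:algo}

\subsection{Intuition}

By Proposition~\ref{prop:basic}, it is enough to cluster the points $y_u$ so that the total variance inside the clusters is $O(\log k)$ in \emph{every} direction. This is the spectral norm objective of~\cite{Sin16}. The new task is to show that its optimum is always small.

\paragraph{One norm at a time.} First fix $X\succeq0$ and consider the $k$-means objective in the norm $|\cdot|_X$. Grow a ball around each point until it has constant leverage, in the manner of Mettu and Plaxton~\cite{MP03}. Only $O(k)$ of these balls can be disjoint. If their radii were large, we could build a map of low energy that is far from the bottom eigenspace, which is impossible. As in~\cite{CMM06,LOT14,LRTV12}, making distant points nearly orthogonal costs a factor $\log k$. This is the only place where that factor enters.

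\paragraph{Universal centers.} Different norms call for different centers, and we need one set of centers for all of them. We choose the centers one at a time with the barrier method of Batson, Spielman and Srivastava~\cite{BSS12}, in the form for matrices of higher rank~\cite{dCSHS16}. Each center fractionally covers some nodes. An upper barrier keeps the variance of the covered nodes small, and a lower barrier makes them see the whole bottom eigenspace.

\paragraph{Uncovered nodes.} Most nodes may remain uncovered. However, the distance to the nearest center is a function of low energy, and it is small on the covered nodes. Since these nodes see the bottom eigenspace, the distance is small on average over all nodes. Duality then gives a fractional assignment of all nodes to the centers.

\paragraph{Rounding.} The fractional assignment cannot always be made integral, as the star in Section~\ref{sec:lower} shows. We round all but $\eps k$ of the nodes, and let each of the others form a part of its own.

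\subsection{Overview}

The main procedure is \textsc{Dendrogram}. It starts from the singletons and repeatedly calls \textsc{Coarsen}, which merges the parts of the current partition. The constant $K$ is that of Theorem~\ref{thm:coarsen}, and $M=900\ln(4k)$. The procedure \textsc{Round} is given in the proof of Lemma~\ref{lem:round}.

\begin{algorithm}[$\textsc{Balls}(F)$, for $F:V\to\R^d$]\leavevmode
\begin{enumerate}
\item For each $u$, let $\rho_u\ge0$ be the least radius such that $\mathcal B_u=\{v:|F_v-F_u|\le\rho_u\}$ has leverage at least $1/4$.
\item Scan the nodes by increasing $\rho_u$. Select $u$ if $\mathcal B_u$ is disjoint from the balls of all nodes selected earlier.
\item Assign each node to a nearest selected node. Return the selected nodes $c$ and their clusters $P_c$.
\end{enumerate}
\end{algorithm}

\begin{algorithm}[$\textsc{Centers}(k,\eps)$]\leavevmode
\begin{enumerate}
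\item Set $T=\lfloor(1+\eps)k\rfloor$, $\eta=\eps/32$ and $\delta=(1-\eps/4)\eta/k$. Start with $Z=\emptyset$, $A=B=0\in\R^{k\times k}$, $\tau=1$, and $q_u=0$ for all $u$.
\item For $t=1,\dots,T$:
\begin{enumerate}
\item Let $l_t=-\eta+t\delta$, $N=(B-l_tI)^{-1}$ and $\Delta=\tr N-k/\eta$. If $\Delta\le0$, move on to the next $t$.
\item Let $X$ be the matrix given by Lemma~\ref{lem:upper} for $A$ and $\tau$, with $p=k$ and $\theta=1/k$.
\item For each center $c$ and cluster $P_c$ returned by $\textsc{Balls}(X^{1/2}y)$, let
\[
A_c=\frac1M\sum_{u\in P_c}\mu_u(1-q_u)(y_u-y_c)(y_u-y_c)^T,\qquad
B_c=\sum_{u\in P_c}\mu_u(1-q_u)x_ux_u^T ,
\]
and let $w_c=(N^2/\Delta-N)\bullet B_c$.
\item Choose $c$ with $w_c\ge1+X\bullet A_c$ and add it to $Z$. Add $A_c/w_c$ to $A$, add $B_c/w_c$ to $B$, and add $1/k$ to $\tau$. For each $u\in P_c$, add $(1-q_u)/w_c$ to $q_u$.
\end{enumerate}
\item Return $Z$.
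\end{enumerate}
\end{algorithm}

\begin{algorithm}[$\textsc{Coarsen}(\Gamma_0,k,\eps)$, for connected $G$]\leavevmode
\begin{enumerate}
\item Let $Z=\textsc{Centers}(k,\eps/2)$. For $P\in\Gamma_0$ and $c\in Z$, let $z_{Pc}=\sqrt{\mu(P)}\,(\overline y_P-y_c)$, where $\overline y_P$ is the mean of $y$ on $P$.
\item By semidefinite programming, find for each $P$ a probability vector $(p_{Pc})_{c\in Z}$ so as to minimize $\|\sum_{P,c}p_{Pc}z_{Pc}z_{Pc}^T\|_2$ up to an additive error of $1$.
\item Apply \textsc{Round} with parameter $\eps/2$. Merge the parts that are assigned to the same center, and keep the unassigned parts as they are.
\end{enumerate}
\end{algorithm}

\begin{algorithm}[$\textsc{Dendrogram}(\eps)$]\leavevmode
\begin{enumerate}
\item Let $D=2K/\eps$. For each $k<n$ with $\lambda_{k+1}>0$, let $g_k=\eps^2\lambda_{k+1}/\log(2k)$, and call $\lfloor\log_Dg_k\rfloor$ the level of $k$.
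\item Start with the partition into singletons. For each level $i$ that occurs, in decreasing order, apply \textsc{Coarsen} to the current partition with the smallest $k$ of level $i$. Call the result $\Gamma^{(i)}$.
\item Extend the chain of partitions $\Gamma^{(i)}$ arbitrarily to a dendrogram.
\end{enumerate}
\end{algorithm}

\section{Analysis of the Algorithm}\label{sec:analysis}

This section proves Theorem~\ref{thm:main}. We have not optimized the constants. In Sections~\ref{sec:balls} and~\ref{sec:centers}, the graph is connected and $\lambda_{k+1}=1$.

\subsection{Preliminaries}

We need two barrier estimates from~\cite{BSS12,dCSHS16}. Their short proofs are in Section~\ref{sec:omitted}.

\begin{lemma}[Upper barrier]\label{lem:upper}
Suppose that $A\prec\tau I$ and $\tr(\tau I-A)^{-1}\le p$, and let $\theta>0$. One can compute $X\succeq0$ with $\tr X\le p+1/\theta$ such that every $Y\succeq0$ with $X\bullet Y\le1$ satisfies
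\[
A+Y\prec(\tau+\theta)I\qquad\text{and}\qquad\tr\big((\tau+\theta)I-A-Y\big)^{-1}\le p .
\]
\end{lemma}

\begin{lemma}[Lower barrier]\label{lem:lowerbar}
Suppose that $B\succ lI$ and $\tr(B-lI)^{-1}\le p$, and let $0<\delta<1/p$. Then $B\succ(l+\delta)I$. Let $N=(B-(l+\delta)I)^{-1}$, and suppose that $\Delta=\tr N-p$ is positive. Then:
\begin{enumerate}
\item[(a)] $\tr N^2/\Delta\ge\tr N/(\delta p)$.
\item[(b)] Every $Y\succeq0$ with $(N^2/\Delta-N)\bullet Y\ge1$ satisfies $\tr(B+Y-(l+\delta)I)^{-1}\le p$.
\end{enumerate}
\end{lemma}

\subsection{Correctness of \textsc{Balls}}\label{sec:balls}

The first lemma bounds the $k$-means cost of an arbitrary embedding by its energy.

\begin{lemma}\label{lem:balls}
For every $F:V\to\R^d$, the procedure $\textsc{Balls}(F)$ returns at most $4k$ centers, and
\[
\sum_c\sum_{u\in P_c}\mu_u|F_u-F_c|^2\le M\,\En(F).
\]
\end{lemma}

\begin{proof}
The selected balls are disjoint and have leverage at least $1/4$, so there are at most $4k$ of them. Every ball $\mathcal B_u$ meets a selected ball of radius at most $\rho_u$. Hence $F_u$ is within distance $2\rho_u$ of a center, and the cost is at most $4\|\rho\|^2$.

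It remains to bound $\|\rho\|^2$. The ball of radius $\rho_v+|F_u-F_v|$ around $F_u$ contains $\mathcal B_v$, so
\begin{equation}\label{eq:lip}
|\rho_u-\rho_v|\le|F_u-F_v| .
\end{equation}
For each scale $s\in\{2^j:j\in\mathbb Z\}$, define the tent function $\chi_s(t)=\max\{0,\min\{t-s,\,4s-t\}\}$. It is $1$-Lipschitz, it is at most $3s/2$, and it vanishes outside $(s,4s)$. Thus each $t$ has $\chi_s(t)\ne0$ for at most two scales. Since $\chi_s(t)\ge t/3$ on $[3s/2,3s]$, we also have $\sum_s\chi_s(t)^2\ge t^2/9$.

Fix $s$, and let $a_u=\chi_s(\rho_u)$ and $\beta=\ln(4k)$. The Gaussian kernel $R_{uv}=\exp(-\beta|F_u-F_v|^2/s^2)$ is positive semidefinite, so it is the Gram matrix of some unit vectors $\psi_u$. Define $\Psi_u=a_u\psi_u$, so that $\|\Psi\|=\|a\|$.

We claim that $\Psi$ is far from the bottom eigenspace. Using $2a_ua_v\langle x_u,x_v\rangle\le a_u^2|x_v|^2+a_v^2|x_u|^2$ and the symmetry of $R$,
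\[
\|Q\Psi\|^2=\sum_{u,v}\mu_u\mu_v\,a_ua_v\langle x_u,x_v\rangle R_{uv}
\le\sum_u\mu_ua_u^2\sum_v\mu_v|x_v|^2R_{uv}.
\]
If $a_u>0$, then $\rho_u>s$, so the nodes $v$ with $|F_u-F_v|\le s$ have total leverage less than $1/4$. The other nodes have total leverage at most $k$, and $R_{uv}\le1/(4k)$ for each of them. The inner sum is therefore at most $1/2$, and $\|Q\Psi\|^2\le\|a\|^2/2$. Proposition~\ref{prop:basic}(c) now gives
\begin{equation}\label{eq:scale}
\|a\|^2\le2\,\En(\Psi).
\end{equation}

To bound the energy, note that
\[
|\Psi_u-\Psi_v|^2=(a_u-a_v)^2+2a_ua_v(1-R_{uv})\le(a_u-a_v)^2+\frac{2\beta a_ua_v}{s^2}|F_u-F_v|^2 .
\]
The first term is nonzero for at most four scales, and it is at most $|F_u-F_v|^2$ by \eqref{eq:lip}. The second is nonzero for at most two scales, and it is at most $\frac92\beta|F_u-F_v|^2$. Summing \eqref{eq:scale} over all scales gives $\|\rho\|^2/9\le2(4+9\beta)\En(F)$. The cost is thus at most $72(4+9\beta)\En(F)\le900\beta\,\En(F)$.
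\end{proof}

\subsection{Correctness of \textsc{Centers}}\label{sec:centers}

We now show that a single small set of centers works for every norm.

\begin{lemma}\label{lem:centers}
For $\eps\in(0,1]$, the procedure $\textsc{Centers}(k,\eps)$ returns a nonempty set $Z$ of at most $(1+\eps)k$ nodes such that, for every $X\succeq0$,
\[
\sum_u\mu_u\min_{c\in Z}|y_u-y_c|_X^2\ \le\ \frac{448M}{\eps^2}\,\tr X .
\]
\end{lemma}

\begin{proof}
Let $l_0=-\eta$. We first show that every round can be carried out, and that after round $t$ we have
\begin{equation}\label{eq:inv}
A\prec\tau I,\qquad\tr(\tau I-A)^{-1}\le k,\qquad B\succ l_tI,\qquad\tr(B-l_tI)^{-1}\le k/\eta .
\end{equation}
These conditions hold for $t=0$. Each update has $w_c\ge1$, so throughout the procedure $0\le q_u\le1$ and $B=\sum_u\mu_uq_ux_ux_u^T$.

Consider round $t$, and apply Lemma~\ref{lem:lowerbar} with $p=k/\eta$. Here $\delta p=1-\eps/4<1$, so $N$ is positive definite. If $\Delta\le0$, then \eqref{eq:inv} already holds.

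Suppose that $\Delta>0$, so that $\tr N>k/\eta$. By Cauchy--Schwarz, $\tr N^2\ge(\tr N)^2/k\ge\tr N/\eta$. Also $l_t\le\eta$, because $t\le2k$. Since $B=N^{-1}+l_tI$,
\[
N^2\bullet B=\tr N+l_t\tr N^2\le2\eta\tr N^2 .
\]
Proposition~\ref{prop:basic}(a) gives $\sum_cB_c=I-B$, and $N\bullet B\ge0$. Together with Lemma~\ref{lem:lowerbar}(a), this yields
\[
\sum_cw_c\ \ge\ (1-2\eta)\frac{\tr N^2}{\Delta}-\tr N
\ \ge\ \Big(\frac{1-\eps/16}{1-\eps/4}-1\Big)\tr N
\ \ge\ \frac{3\eps}{16}\cdot\frac k\eta\ =\ 6k .
\]
On the other hand, there are at most $4k$ clusters. By Lemma~\ref{lem:balls}, Proposition~\ref{prop:basic}(b) and Lemma~\ref{lem:upper},
\[
\sum_cX\bullet A_c\le\En(X^{1/2}y)\le\tr X\le2k .
\]
Hence some $c$ has $w_c\ge1+X\bullet A_c$. For this $c$, Lemma~\ref{lem:upper} applies to $Y=A_c/w_c$, and Lemma~\ref{lem:lowerbar}(b) applies to $Y=B_c/w_c$. This proves \eqref{eq:inv}.

At the end we have $\tau\le3$, so $A\preceq3I$. Since $\eta/k\ge\delta$ and $T+1>(1+\eps)k$,
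\[
\lambda_{\min}(B)\ \ge\ l_T+\frac\eta k\ \ge\ -\eta+(T+1)\delta\ \ge\ \big((1+\eps)(1-\eps/4)-1\big)\eta\ \ge\ \frac{\eps^2}{64}.
\]
In particular $Z$ is nonempty, and clearly $|Z|\le T$.

Now fix any $X\succeq0$, and let $h_u=\min_{c\in Z}|y_u-y_c|_X$. Write $\|f\|_q^2=\sum_u\mu_uq_uf_u^2$. The distance to a set is $1$-Lipschitz, so $\En(h)\le\En(X^{1/2}y)\le\tr X$. Each increment of $q_u$ came with a matching term of $A$ for some center in $Z$, so
\[
\|h\|_q^2\le M\,X\bullet A\le3M\tr X .
\]
Split $h=h'+h''$ with $h'=Qh$. Then $\|h''\|^2\le\En(h)$ by Proposition~\ref{prop:basic}(c). The lower bound on $B$ gives
\[
\frac{\eps^2}{64}\|h'\|^2\le\|h'\|_q^2\le2\|h\|_q^2+2\|h''\|^2 .
\]
Therefore $\|h\|^2=\|h'\|^2+\|h''\|^2\le64\eps^{-2}(6M+3)\tr X\le448M\eps^{-2}\tr X$.
\end{proof}

\subsection{Correctness of \textsc{Round}}

The rounding step is a statement about vectors alone.

\begin{lemma}\label{lem:round}
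Consider finitely many items $P$. Each has a finite list of options $z_{Pc}\in\R^k$ and a probability vector $(p_{Pc})_c$. Suppose that $\sum_{P,c}p_{Pc}z_{Pc}z_{Pc}^T\preceq\sigma_0I$ with $\sigma_0>0$, and let $\eps\in(0,1]$. In polynomial time, one can choose an option $c(P)$ for all but at most $\eps k$ of the items, so that
\[
\sum_{P\text{ assigned}}z_{P,c(P)}z_{P,c(P)}^T\preceq O(\sigma_0/\eps)\,I .
\]
\end{lemma}

\begin{proof}
The procedure has two phases.

\emph{Phase 1: down to $O(k)$ fractional items.} We maintain a number $\sigma$ with $\sum p_{Pc}z_{Pc}z_{Pc}^T\preceq\sigma I$, starting from $\sigma_0$. Let $E=\sum_P(|\mathrm{supp}\,p_P|-1)$. While $E\ge4C_0k$, do the following.

Within each item, pair up the options of positive probability, leaving at most one unpaired. This produces $m\ge E/2$ pairs in total. If the $i$th pair consists of the options $c,c'$ of $P$, with $p_{Pc}\le p_{Pc'}$, let
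\[
A_i=\frac{p_{Pc}}{\sigma}\begin{pmatrix}z_{Pc}z_{Pc}^T&0\\0&z_{Pc'}z_{Pc'}^T\end{pmatrix}.
\]
Then $\sum_iA_i\preceq I_{2k}$, so Theorem~\ref{thm:pc} provides a vector $\xi$. After negating $\xi$ if necessary, at least $c_0m/2$ of its entries equal $1$. For each pair, subtract $\xi_ip_{Pc}$ from $p_{Pc}$ and add the same amount to $p_{Pc'}$. Each $p_P$ remains a probability vector, and no support grows.

Every entry $\xi_i=1$ removes an option, so the new value of $E$ is at most $(1-c_0/4)E$. The change in $\sum p_{Pc}z_{Pc}z_{Pc}^T$ is the difference of the two diagonal blocks of $\sigma\sum_i\xi_iA_i$. Its norm is at most $4C_0\sigma\sqrt{k/E}$, and we increase $\sigma$ by this amount. Since $E$ decreases geometrically and is at least $4C_0k$ in each iteration, the numbers $\sqrt{k/E}$ have a bounded sum. Hence $\sigma=O(\sigma_0)$ at the end.

Assign every item that has a single option left. These items contribute at most $\sigma I$, and $m_0\le4C_0k$ items remain.

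\emph{Phase 2: down to $\eps k$ unassigned items.} Let $s=\lfloor\eps k\rfloor+1$ and $Y_{Pc}=z_{Pc}z_{Pc}^T/\sigma$. Start with $A=0$ and $\tau=2k/s$, so that $\tr(\tau I-A)^{-1}=s/2$.

While $m\ge s$ items are unassigned, take $X$ from Lemma~\ref{lem:upper} with $p=s/2$ and $\theta=2/m$. Summing over the unassigned items, we have
\[
\sum_{P,c}p_{Pc}\,X\bullet Y_{Pc}\le\tr X\le s/2+m/2\le m .
\]
So some unassigned $P$ has an option $c$ with $X\bullet Y_{Pc}\le1$. Assign it, add $Y_{Pc}$ to $A$, and add $\theta$ to $\tau$. At the end, at most $s-1\le\eps k$ items are unassigned, and
\[
A\prec\tau I\qquad\text{with}\qquad\tau\le\frac{2k}s+\frac{2m_0}s=O(1/\eps).
\]
The items assigned in this phase contribute $\sigma A$.
\end{proof}

\subsection{Correctness of \textsc{Coarsen}}

\begin{theorem}\label{thm:coarsen}
There is an absolute constant $K\ge1$ such that the following holds for every graph. Suppose that $\lambda_{k+1}>0$, $\gamma(\Gamma_0)>0$ and $\eps\in(0,1]$. In polynomial time one can find a partition $\Gamma$ that is refined by $\Gamma_0$, has at most $(1+\eps)k$ parts, and satisfies
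\[
\frac1{\gamma(\Gamma)}\ \le\ \frac K\eps\left(\frac{\log(2k)}{\eps^2\lambda_{k+1}}+\frac1{\gamma(\Gamma_0)}\right).
\]
\end{theorem}

\begin{proof}
Suppose first that $G$ is connected, and scale so that $\lambda_{k+1}=1$. Write $\gamma_0=\gamma(\Gamma_0)$. Let $M_1=1792M/\eps^2$, which is the constant of Lemma~\ref{lem:centers} for the parameter $\eps/2$.

Take $X\succeq0$ with $\tr X=1$. For $u\in P\in\Gamma_0$, the triangle inequality gives
\[
\min_{c\in Z}|\overline y_P-y_c|_X^2\le2\min_{c\in Z}|y_u-y_c|_X^2+2|y_u-\overline y_P|_X^2 .
\]
Multiply by $\mu_u$ and sum over $u$. Lemma~\ref{lem:centers} bounds the first term. The definition of $\gamma_0$, applied to $X^{1/2}y$, bounds the second. We obtain
\[
\sum_P\min_{c\in Z}|z_{Pc}|_X^2\le2M_1+2/\gamma_0 .
\]
By the minimax theorem, applied to the bilinear function $(p,X)\mapsto\sum_{P,c}p_{Pc}|z_{Pc}|_X^2$,
\[
\min_p\Big\|\sum_{P,c}p_{Pc}z_{Pc}z_{Pc}^T\Big\|_2=\max_{X\succeq0,\ \tr X=1}\ \sum_P\min_{c\in Z}|z_{Pc}|_X^2 .
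\]
So Lemma~\ref{lem:round} applies with $\sigma_0=2M_1+2/\gamma_0+1$. The resulting partition $\Gamma$ has at most $(1+\eps/2)k+\eps k/2$ parts.

Now let $f\in\R^V$, and split it as $f=f'+f''$ with $f'=Qf$. Let $b$ be the vector given by Proposition~\ref{prop:basic}(d) for $f'$. Consider the vector that equals $f'_{c(P)}$ on each assigned part $P$, and equals the mean of $f'$ on each unassigned part. It is constant on the parts of $\Gamma$. Comparing $f'$ with it gives
\[
\|\G^\perp f'\|^2\le\|\G_0^\perp f'\|^2+\sum_{P\text{ assigned}}\langle b,z_{P,c(P)}\rangle^2\le\omega\,\En(f'),
\qquad \omega=\frac1{\gamma_0}+O\Big(\frac{\sigma_0}\eps\Big).
\]
Also $\|\G^\perp f''\|^2\le\|f''\|^2\le\En(f'')$, and $\En(f)=\En(f')+\En(f'')$. By the triangle inequality and Cauchy--Schwarz, $\|\G^\perp f\|^2\le(\omega+1)\En(f)$. This is the stated bound.

If $G$ is disconnected, we treat each component separately. Indicator vectors of components have zero energy and $\gamma(\Gamma_0)>0$, so each part of $\Gamma_0$ lies in one component. Let $k_a\ge1$ be the number of eigenvalues of component $a$ that are smaller than $\lambda_{k+1}$. Then $\sum_ak_a\le k$. If component $a$ has exactly $k_a$ nodes, keep its parts. Otherwise its $(k_a+1)$st eigenvalue is at least $\lambda_{k+1}$, and we apply the connected case with $k_a$ in place of $k$. The gap of the combined partition is the least of the gaps in the components.
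\end{proof}

\subsection{Correctness of \textsc{Dendrogram}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $1/\gamma(\Gamma^{(i)})\le D^{1-i}$, by induction on the levels in decreasing order. The input $\Gamma_0$ at level $i$ is either the partition into singletons or the output of a level $i'>i$. In both cases $1/\gamma(\Gamma_0)\le D^{-i}$. The value of $k$ used at level $i$ has $g_k\ge D^i$. By Theorem~\ref{thm:coarsen},
\[
\frac1{\gamma(\Gamma^{(i)})}\le\frac D2\big(D^{-i}+D^{-i}\big)=D^{1-i}.
\]

Now take any $k$. If $\lambda_{k+1}=0$, there is nothing to prove. Otherwise let $i$ be the level of $k$. The partition $\Gamma^{(i)}$ was built with the smallest index of level $i$, so it has at most $\lfloor(1+\eps)k\rfloor$ parts. Hence $\Gamma_m$ refines it for every $m\ge\lfloor(1+\eps)k\rfloor$, and
\[
\gamma(\Gamma_m)\ \ge\ D^{i-1}\ \ge\ \frac{g_k}{D^2}\ =\ \frac{\eps^4}{4K^2}\cdot\frac{\lambda_{k+1}}{\log(2k)} .
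\]
There are fewer than $n$ levels, so the running time is polynomial.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{\textsc{$k$-expansion}}\label{sec:app-cuts}

Let $\Gamma$ be a partition with $\gamma(\Gamma)\ge g>0$, and let $\kappa>0$. Form a graph $G^+$ by adding one terminal for each part $P$, joined to each $u\in P$ by an edge of weight $\kappa\mu_u$. Such edges are familiar from cut improvement~\cite{AL08}.

For $\mathcal A\subseteq\Gamma$, let $V_{\mathcal A}$ be the union of its parts and let $\mu(\mathcal A)=\mu(V_{\mathcal A})$. The minimum cut of $G^+$ that separates the terminals of $\mathcal A$ from the other terminals has value
\[
\mathrm{cut}(\mathcal A)=\min_{S\subseteq V}\ \big\{C(S,\overline S)+\kappa\,\mu(S\triangle V_{\mathcal A})\big\}.
\]
The \emph{terminal problem} asks for $k$ disjoint nonempty subsets of $\Gamma$ that minimize the largest ratio $\mathrm{cut}(\mathcal A)/\mu(\mathcal A)$. Let $\psi_k$ be its optimum. The next lemma shows that this problem is essentially equivalent to the original one.

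\begin{lemma}\label{lem:terminal}
\begin{enumerate}
\item[(a)] If $\phi_k<g/2$, then $\displaystyle\psi_k\le\frac{1+2\kappa/g}{1-2\phi_k/g}\,\phi_k$.
\item[(b)] Given a solution of the terminal problem of value $\psi<\kappa$, one can find in polynomial time $k$ disjoint nonempty subsets of $V$, each of expansion at most $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S$ be one of the $k$ optimal sets, and let $\mathcal A$ consist of the parts that have more than half of their weight in $S$. Disjoint sets $S$ give disjoint families $\mathcal A$. A part with weight $a$ inside $S$ and weight $b$ outside contributes $ab/(a+b)\ge\min(a,b)/2$ to $\|\G^\perp\mathbf 1_S\|^2$. Therefore
\[
\mu(S\triangle V_{\mathcal A})\le2\|\G^\perp\mathbf 1_S\|^2\le\frac{2C(S,\overline S)}g\le\frac{2\phi_k}g\,\mu(S).
\]
It follows that $\mathrm{cut}(\mathcal A)\le(1+2\kappa/g)\phi_k\mu(S)$ and $\mu(\mathcal A)\ge(1-2\phi_k/g)\mu(S)>0$.

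(b) Let $\mathcal A_1,\dots,\mathcal A_k$ be the solution. Let $U_i$ be an inclusion-minimal minimum cut of $G^+$ whose terminals are exactly $\mathcal A_i$. For $i\ne j$, the sets $U_i\setminus U_j$ and $U_j\setminus U_i$ have the same terminals as $U_i$ and $U_j$, and their total boundary is no larger. So they are minimum cuts too, and minimality forces $U_i\cap U_j=\emptyset$.

Put $S_i=U_i\cap V$ and $d_i=\mu(S_i\triangle V_{\mathcal A_i})$. Then
\[
C(S_i,\overline{S_i})+\kappa d_i\le\psi\mu(\mathcal A_i)\le\psi\mu(S_i)+\psi d_i .
\]
Since $\psi<\kappa$, the set $S_i$ is nonempty and has expansion at most $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}]
Apply Theorem~\ref{thm:main} with $\eps=1$ to get a partition with $m\le2r$ parts and gap at least $g=c\lambda_{r+1}/\log(2r)$. Let $\kappa=\delta g/4$. For $K_1$ large enough, the hypothesis gives $\phi_k\le\delta g/(16\alpha)$. By Lemma~\ref{lem:terminal}(a),
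\[
\psi_k\le\frac{1+\delta/2}{1-\delta/8}\,\phi_k\le(1+\delta)\phi_k ,
\]
and so $\alpha\psi_k<\kappa$. By Lemma~\ref{lem:terminal}(b), it suffices to approximate the terminal problem within a factor $\alpha$.

(a) For $k=2$, the terminal problem minimizes $\mathrm{cut}(\mathcal A)/\min\{\mu(\mathcal A),\mu(\Gamma\setminus\mathcal A)\}$. Up to a factor $2$ and a scaling, this is the sparsest cut problem in $G^+$ with demand $\mu(P)\mu(P')$ between the terminals $P$ and $P'$. Arora, Lee and Naor~\cite{ALN08} approximate sparsest cut within $O(\sqrt{\log m}\log\log m)$ when the demands are supported on $m$ nodes.

(b) We use two known polynomial time constructions. The first gives a graph on the $m$ terminals alone, whose cuts approximate the function $\mathrm{cut}(\cdot)$ within a factor $O(\log m/\log\log m)$~\cite{CLLM10}. The second takes any graph on $m$ nodes and gives a weighted tree with these nodes as leaves, whose minimum cuts between sets of leaves approximate the cuts of the graph within a factor $O(\log^2m\log\log m)$~\cite{HHR03}. Together they give a tree with
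\[
\mathrm{cut}(\mathcal A)\le\mathrm{cut}_{\mathrm{tree}}(\mathcal A)\le O(\log^3m)\,\mathrm{cut}(\mathcal A)\qquad\text{for all }\mathcal A .
\]
Give leaf $P$ the weight $\mu(P)$, and give the inner nodes weight zero. By the uncrossing argument in Lemma~\ref{lem:terminal}(b), the tree has $k$ disjoint node sets of positive weight and expansion $O(\log^3m)\psi_k$. Conversely, the leaves of any $k$ such sets solve the terminal problem with no larger value.

On a tree the problem is easy~\cite{DJS13}. We may assume that the sets are connected. For a given threshold $\psi$, work from the leaves upward. For each node and each number of sets completed below it, record whether the node can be left unused. Also record the least value of (boundary so far) $-\ \psi\cdot$(weight so far) for an unfinished set containing the node, separately for sets with and without a leaf. This dynamic program decides whether $\psi$ is achievable, and a binary search over $\psi$ finishes the proof.

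(c) Compute $\mathrm{cut}(\mathcal A)$ for all $2^m$ subsets. Dynamic programming over subsets then finds the best $k$ disjoint ones in time $3^m\mathrm{poly}(n)$.
\end{proof}

\subsection{Matrix and Graph Approximations}\label{sec:app-matrix}

\begin{proof}[Proof of Corollary~\ref{cor:matrix}]
Theorem~\ref{thm:main} with $\eps=1$ gives a partition with at most $2k$ parts and $\gamma(\Gamma)\ge g$.

(a) Such a vector has $\En(f)\le\lambda_j\|f\|^2$.

(b) For all $\lambda\ge0$ we have $\lambda e^{-2t\lambda}\le1/(2et)$. So $\|\G^\perp H_tf\|^2\le\En(H_tf)/g\le\|f\|^2/(2etg)$. Now write $H_t-\G^\Pi H_t\G^\Pi=\G^\perp H_t+\G^\Pi H_t\G^\perp$. Each of the two terms has norm at most $1/\sqrt{2etg}$.

(c) This is the classical two-grid argument~\cite{XZ17}. The coarse correction subtracts from the error its best piecewise constant approximation in the energy norm. The remaining error $f$ has no more energy than before, and it satisfies $\G^\Pi Lf=0$. Hence
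\[
\En(f)=\langle\G^\perp f,Lf\rangle\le\sqrt{\En(f)/g}\ \|Lf\| ,
\]
which means that $\|Lf\|^2\ge g\,\En(f)$. After the smoothing step, the energy is
\[
\En(f-Lf/\Lambda)\le\En(f)-\|Lf\|^2/\Lambda\le(1-g/\Lambda)\,\En(f). \qedhere
\]
\end{proof}

\section{Both Losses Are Necessary}\label{sec:lower}

Both examples have unit node weights and unit edge weights.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) Take the hypercube $\{\pm1\}^d$ with $d=\lceil4\log k\rceil\le5\log k$. Its Laplacian has the eigenvalue $2j$ with multiplicity $\binom dj$. Since $\sum_{j\le d/100}\binom dj\le2^{d/10}\le k$, we have $\lambda_{k+1}\ge d/50$.

Let $\Gamma$ have at most $k^2\le2^{d/2}$ parts. Let $U$ be a uniformly random node and let $P$ be its part. Then
\[
\sum_iH(U_i\mid P)\ge H(U\mid P)\ge d/2 ,
\]
so some coordinate has $H(U_i\mid P)\ge1/2$. The entropy in bits of a $\pm1$ variable is at most its standard deviation. By Jensen's inequality, the expected variance of $U_i$ given $P$ is at least $1/4$. The $i$th coordinate function $f$ therefore has $\|\G^\perp f\|^2\ge n/4$, while $\En(f)=2n$. Hence $\gamma(\Gamma)\le8\le400\lambda_{k+1}/d\le100\lambda_{k+1}/\log k$.

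(b) Take $t$ disjoint stars with $D$ leaves each. One star has the eigenvalues $0$, $1$ (with multiplicity $D-1$) and $D+1$. So $\lambda_{k+1}=D+1$, and $n=(1+1/D)k$.

A partition into fewer than $n$ parts has a part with at least two nodes. If this part meets two stars, then $\gamma(\Gamma)=0$. Otherwise it contains a leaf. The indicator vector $f$ of that leaf has $\En(f)=1$ and $\|\G^\perp f\|^2\ge1/2$, so $\gamma(\Gamma)\le2$.
\end{proof}

\section{Omitted Proofs}\label{sec:omitted}

Both barrier lemmas rest on one calculation. Let $N\succ0$ and $Y\succeq0$, and put $W=N^{1/2}YN^{1/2}$. The eigenvalues of $W$ lie in $[0,w]$, where $w=\tr W=N\bullet Y$. Hence $(I+W)^{-1}\preceq I-W/(1+w)$. If $w<1$, then also $I-W\succ0$ and $(I-W)^{-1}\preceq I+W/(1-w)$. Taking inner products with $N$ gives
\begin{equation}\label{eq:sm}
\tr(N^{-1}+Y)^{-1}\le\tr N-\frac{N^2\bullet Y}{1+N\bullet Y},\qquad
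\tr(N^{-1}-Y)^{-1}\le\tr N+\frac{N^2\bullet Y}{1-N\bullet Y},
\end{equation}
where the second inequality assumes $N\bullet Y<1$.

\subsection{Proof of Lemma~\ref{lem:upper}}

Let $N=((\tau+\theta)I-A)^{-1}$ and $\Delta=\theta\tr N^2$. Comparing eigenvalues shows that $\tr N+\Delta\le\tr(\tau I-A)^{-1}\le p$. Take $X=N^2/\Delta+N$, whose trace is at most $1/\theta+p$.

If $X\bullet Y\le1$, then $N\bullet Y<1$ and $N^2\bullet Y\le\Delta(1-N\bullet Y)$. Thus $N^{-1}-Y\succ0$, and \eqref{eq:sm} gives $\tr(N^{-1}-Y)^{-1}\le\tr N+\Delta\le p$. \qed

\subsection{Proof of Lemma~\ref{lem:lowerbar}}

Let $a_i$ be the eigenvalues of $(B-lI)^{-1}$. Each is at most $p<1/\delta$, so $B\succ(l+\delta)I$. The corresponding eigenvalues $b_i$ of $N$ satisfy $b_i-a_i=\delta a_ib_i$. Since $\sum_ia_i\le p$, we have $\Delta\le\delta\sum_ia_ib_i$. Moreover,
\[
\sum_ia_i\sum_jb_j^2-\sum_ia_ib_i\sum_jb_j=\frac\delta2\sum_{i,j}a_ia_j(b_i-b_j)^2\ge0 .
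\]
So $\Delta\tr N\le\delta p\tr N^2$, which is (a). The hypothesis of (b) says that $N^2\bullet Y\ge\Delta(1+N\bullet Y)$. By \eqref{eq:sm}, $\tr(N^{-1}+Y)^{-1}\le\tr N-\Delta=p$. \qed

\end{document}
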